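# Stability of Exceptional Bundles on Calabi–Yau Hypersurfaces.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bundle obtained by mutations from the line bundles on $\mathbb P^n$ is slope stable on every smooth hypersurface of degree $n+1$, and on a general hypersurface of any larger degree. No smaller degree has this property. The first part computes the cohomology of a complex of quiver Hecke modules. The second part lifts helices to modules over a quantum affine algebra. The third part combines these results to construct supernatural bundles for every mutated helix, and deduces the stability.

## Introduction.

Let $E$ be an exceptional bundle on $\mathbb P^n$, so that $\operatorname{Hom}(E,E)=\mathbb C$ and $\operatorname{Ext}^i(E,E)=0$ for $i>0$. Let $Y$ be a smooth hypersurface of degree $n+1$. By Serre duality $E|_Y$ is spherical. In particular it is simple, and it is rigid when $n\ge3$. This paper asks whether it is stable.

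For $n=2$, and for anticanonical curves on del Pezzo surfaces, the answer is yes, because a simple bundle on an elliptic curve is stable [KO]. For $n=3$ it is yes on quartics of Picard number one, by a lemma of Mukai [M]. Zube [Zu] used this to prove the stability of exceptional bundles on $\mathbb P^3$. Both arguments need $\dim Y\le2$.

On the quintic threefold the restrictions of mutated line bundles were proposed as rigid D-branes [DFR, GJ, T]. They define BPS states at large volume only if they are stable. A finite list of bundles on the general quintic was examined in [Br2]. The restriction theorems of [Fl] and [La] do not answer the question, since they require a degree that grows with the rank, and the ranks here are unbounded. They also assume semistability on $\mathbb P^n$. For $n\ge4$ that has been established for particular families, such as Steiner bundles [Br1, CHS].

We answer the question in all dimensions for all *constructive* bundles, that is, bundles obtained from $\mathcal O,\dots,\mathcal O(n)$ by mutations. **Every constructive bundle is stable on every smooth hypersurface of degree $n+1$.** It is also semistable on every smooth complete intersection of such hypersurfaces, down to curves, and stable on a general hypersurface of any larger degree. The bound $n+1$ is sharp (Theorem 3.1.1). Whether every exceptional bundle is constructive is a separate question, which is not treated here.

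We detect semistability by the vanishing of cohomology of a tensor product, following Faltings [Fa]. The bundles needed for this come from Theorem 3.1.2: any $n$ members of a constructive helix are orthogonal to a nonzero vector bundle. For the helix of line bundles this is the existence of supernatural bundles [ES, EFW].

To construct these bundles we use a complex whose Euler characteristic is the Laplace expansion of a determinant. It is exact when two rows coincide (first part). Complexes of this kind go back to Zelevinsky [Ze], and Sam and VandeBogert [SV] used them to construct pure resolutions over Koszul algebras. In the second part we transfer the complex to an arbitrary constructive helix. For this we identify mutations with the reflections of duality data introduced by Kashiwara, Kim, Oh and Park [KKOP2]. A related braid group action on Grassmannian cluster algebras is due to Fraser [Fr].

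## Notations.

We fix $n\ge3$ and put $d=n+1$.

The ground field $\Bbbk$ is the algebraic closure of $\mathbb C(q)$. It is isomorphic to $\mathbb C$ as an abstract field, so our geometric statements hold over $\mathbb C$.

Stability means slope stability with respect to $\mathcal O(1)$, and $\mu$ denotes the slope.

$K_0$ is the Grothendieck ring of $\mathbb P^n$ and $\chi(\cdot,\cdot)$ is its Euler form. The components $\operatorname{ch}_i$ of the Chern character are regarded as rational numbers.

Compositions are written as maps $\operatorname{Hom}(E,F)\otimes\operatorname{Hom}(F,G)\to\operatorname{Hom}(E,G)$.

$[a,b]$ is an interval of integers.

## 1. Path Modules.

### 1.1 Quiver Hecke Algebras.

In this part a *module* is a finite-dimensional graded module over a quiver Hecke algebra [KL, Ro] of the type $A$ diagram with vertices $\mathbb Z$. Shifts of the grading are suppressed.

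A module $M$ of height $h$ is a direct sum of spaces $e(w)M$ indexed by words $w\in\mathbb Z^h$. The algebra is generated by the idempotents $e(w)$, the dots, and the crossings $\tau_1,\dots,\tau_{h-1}$. The *character* of $M$ is the function $w\mapsto\dim e(w)M$. We call $w$ a *word of $M$* if $e(w)M\neq0$.

Let $\langle c\rangle$ be the one-dimensional module with word $(c)$. Let $\partial_cM$ be the sum of the $e(w)M$ over the words beginning with $c$, regarded as a module of height $h-1$. The functor $\partial_c$ is exact. The convolution product is denoted by $A\circ B$.

We shall use the following facts from [KL, §2 and Theorem 3.17] and [LV, Theorem 2.2].

**1.1.1 Theorem.**

1. *The characters of the simple modules are linearly independent. Every character is unchanged by exchanging adjacent letters that differ by at least $2$. If $|a-b|=1$, then twice its value on $(\dots,a,b,a,\dots)$ is the sum of its values on $(\dots,a,a,b,\dots)$ and $(\dots,b,a,a,\dots)$.*
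2. *Convolution is exact, associative and left adjoint to restriction.*
3. *(Mackey filtration.) There is a natural exact sequence*
$$0\to(\partial_cA)\circ B\to\partial_c(A\circ B)\to A\circ\partial_cB\to0 .$$
*For three factors, both bracketings give the same three-step filtration.*
4. *Let $\varepsilon:\operatorname{Res}(A\circ B)\to B\boxtimes A$ be the projection onto the top quotient of the Mackey filtration. Then $f\mapsto\varepsilon f$ is a bijection $\operatorname{Hom}(M,A\circ B)\to\operatorname{Hom}(\operatorname{Res}M,B\boxtimes A)$.*

### 1.2 Paths.

Let $I\subset\mathbb Z$ be finite. If $c\in I$ and $c+1\notin I$, let $s_cI$ be the set obtained by replacing $c$ with $c+1$. Otherwise $s_cI$ is undefined, and any module or complex whose notation contains it is zero.

**Definition.** A *path* from $I$ to $Y$ is a word $(c_1,\dots,c_h)$ such that $s_{c_h}\cdots s_{c_1}I=Y$.

**1.2.1 Lemma.** *Let $I=\{i_1<\dots<i_k\}$ and $Y=\{y_1<\dots<y_k\}$.*

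a) *A path from $I$ to $Y$ exists if and only if $i_s\le y_s$ for all $s$. In this case the paths form a single class under the exchanges in 1.1.1(1), and they form a basis of a simple module $L(I,Y)$. The dots act by zero. The crossing $\tau_r$ exchanges the letters in places $r,r+1$ if they differ by at least $2$, and otherwise acts by zero.*

b) *Put $L(I,Y)=0$ if there is no path. Then $\partial_cL(I,Y)=L(s_cI,Y)$.*

c) *If $L(s_cI,Y)\ne0$, there is an epimorphism $\langle c\rangle\circ L(s_cI,Y)\to L(I,Y)$.*

*Proof.* The moves preserve the order of the elements, so the inequalities are necessary. If they hold, move the largest element to its target first, then the next one, and so on.

The paths are the content words of the standard tableaux of a skew diagram, so they form one class under exchanges. Between two occurrences of $c$ in a path, both $c-1$ and $c+1$ occur. Hence this class defines a simple homogeneous module with the stated action [KR, Theorem 3.4].

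Statement b) is clear. By adjunction it gives a nonzero map in c), and this map is onto because $L(I,Y)$ is simple. $\square$

Put $Z(a,b)=L(\{a\},\{b\})$. This module is zero for $a>b$ and is the unit object for $a=b$. For $a<b$ it has the single word $(a,\dots,b-1)$. Concatenation gives associative products
$$\nu:Z(a,b)\circ Z(b,c)\to Z(a,c).$$

The paths from $I$ to $s_xY$ which end with $x$ span $L(I,Y)\boxtimes\langle x\rangle$. By 1.1.1(4) there is a unique morphism
$$\eta:L(I,s_xY)\to\langle x\rangle\circ L(I,Y)$$
such that $\varepsilon\eta$ is this identification.

### 1.3 The Laplace Complex.

Fix an interval $X$ of $k+1$ integers. For $a\in\mathbb Z$ and a set $I$ of $k$ integers, put
$$C^x(a,I)=Z(a,x)\circ L(I,X\setminus x),\qquad x\in X,$$
and place this module in degree $x-\min X$. If $x,x+1\in X$, then $X\setminus x=s_x(X\setminus(x+1))$. Thus we have morphisms
$$\varphi=(\nu\circ1)(1\circ\eta):C^x(a,I)\to C^{x+1}(a,I).$$

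The aim of this section is the following statement.

**1.3.1 Proposition.** *$C(a,I)$ is a complex. If $a\in I$, it is exact. If $a\notin I$, its cohomology is $L(I\cup\{a\},X)$, placed in degree $\#\{i\in I:i<a\}$.*

**1.3.2 Lemma.** *We have $\varphi^2=0$. For every $c$ there is an exact sequence of complexes*
$$0\to C'\to\partial_cC(a,I)\to C(a,s_cI)\to0,\tag{1}$$
*where $C'=C(a+1,I)$ if $c=a$, and $C'=0$ otherwise.*

*Proof.* The map $\varphi^2$ factors through $1\circ f$, where
$$f:L(I,X\setminus x)\to Z(x,x+2)\circ L(I,X\setminus(x+2)).$$
Every word of the target of $\varepsilon f$ ends with $x+1$. No path to $X\setminus x$ ends with $x+1$, because that move leaves $x+1$ vacant. So $\varepsilon f=0$, and hence $f=0$.

The terms of (1) are given by 1.1.1(3) and 1.2.1 b). It remains to compare the differentials. Write $Z=Z(a,x)$, $M=L(I,X\setminus x)$ and $M'=L(I,X\setminus(x+1))$. The filtration of $\partial_c(Z\circ\langle x\rangle\circ M')$ has bottom term $(\partial_cZ)\circ\langle x\rangle\circ M'$ and top quotient $Z\circ\langle x\rangle\circ\partial_cM'$. By naturality, $\varphi$ preserves the submodules in (1) and induces the differential of $C'$ on them. On the quotients it induces $(\nu\circ1)(1\circ\eta')$, where
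$$\eta':\partial_cM\xrightarrow{\ \partial_c\eta\ }\partial_c(\langle x\rangle\circ M')\xrightarrow{\ p\ }\langle x\rangle\circ\partial_cM'$$
and $p$ is the Mackey projection.

Let $h$ be the height of $M$. If $h\le1$ the target of $\eta'$ is zero, so assume $h\ge2$. If $u$ spans $\langle x\rangle$, then
$$\langle x\rangle\circ M'=\bigoplus_{r=1}^h\tau_{r-1}\cdots\tau_1(u\otimes M').$$
The map $\varepsilon$ extracts the component with $r=h$. The map $p$ kills the component with $r=1$ and lowers $r$ by one in the others. Therefore $\varepsilon p=\varepsilon$. By uniqueness, $\eta'$ is the map $\eta$ for the set $s_cI$. $\square$

*Proof of Proposition 1.3.1.* We use induction on the height $h=\sum X-\sum I-a$. For $h<0$ all the modules vanish. For $h=0$ the term $C^x$ is nonzero exactly when $a=x$ and $I=X\setminus x$, and the statement follows. Let $h>0$.

*Step 1. Suppose $a\notin I$.* Put $J=I\cup\{a\}$ and $t=\#\{i\in I:i<a\}$. By (1), the complex $\partial_cC(a,I)$ is $C(a+1,I)$ for $c=a$, and $C(a,s_cI)$ for $c\ne a$.

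If $s_cJ$ is undefined, this complex is either zero or exact by induction. If $s_cJ$ is defined, its cohomology is $L(s_cJ,X)$ in degree $t$. Thus the cohomology of $C(a,I)$ lies in degree $t$ and has the character of $L(J,X)$. By 1.1.1(1) it is isomorphic to $L(J,X)$.

*Step 2. Suppose $a\in I$.* Let $H$ be a cohomology module of $C(a,I)$. By (1) and induction,
$$\partial_cH=0\qquad\text{for }c\neq a.\tag{2}$$
If $a+1\in I$, then $\partial_aC(a,I)=C(a+1,I)$ is exact as well, and $H=0$.

Let $a+1\notin I$, and put $J=I\cup\{a+1\}$. If $J=X$, the only nonzero terms are $C^a=C^{a+1}=\langle a\rangle$, and $\varphi$ is the identity. So assume that $J\ne X$ and $H\neq0$.

For $c=a$, both outer complexes in (1) have cohomology $L(J,X)$. Hence every word of $H$ has the form $(a,w)$, where $w$ is a path from $J$ to $X$. By 1.1.1(1) and 1.2.1 a), all words of this form occur in $H$.

The first letter $c$ of such a path is neither $a-1$ nor $a$, since $a,a+1\in J$. If $|c-a|\ge2$, an exchange gives a word of $H$ beginning with $c$, contrary to (2). So every path begins with $a+1$.

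Consequently the element $a+1$ of $J$ has a target $y>a+1$ in $X$. Since $X$ is an interval, the target of $a$ is $y-1>a$. There is therefore a path $(a+1,a,w')$, and $(a,a+1,a,w')$ is a word of $H$. By 1.1.1(1), either $(a,a,a+1,w')$ or $(a+1,a,a,w')$ is a word of $H$. The first is impossible because no path from $J$ begins with $a$. The second contradicts (2). $\square$

## 2. Lifts of Helices.

### 2.1 Constructive Helices.

A *helix* on $\mathbb P^n$ is a sequence $(E_a)_{a\in\mathbb Z}$ such that $E_{a+d}=E_a(d)$ and any $d$ consecutive members form a full exceptional collection. Its *left mutation at $j$* is defined by
$$E'_a=\ker\bigl(E_a\otimes\operatorname{Hom}(E_a,E_{a+1})\to E_{a+1}\bigr),\qquad E'_{a+1}=E_a\qquad(a\equiv j\bmod d).$$
The other members are unchanged. The inverse operation is a right mutation.

**Definition.** A helix is *constructive* if it is obtained from $(\mathcal O(a))$ by mutations and shifts of the numbering. Its members are *constructive bundles*.

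The following facts are proved in [GR], [B] and [BP].

**2.1.1 Theorem.** *The members of a constructive helix are vector bundles, and the evaluation maps above are onto. For $a\le b$ and $t>0$ we have $\operatorname{Ext}^t(E_a,E_b)=0$. The algebra $\bigoplus_{a\le b}\operatorname{Hom}(E_a,E_b)$ is quadratic. That is, it is generated by the spaces $U_a=\operatorname{Hom}(E_a,E_{a+1})$, subject to the relations*
$$R_a=\ker\bigl(U_a\otimes U_{a+1}\to\operatorname{Hom}(E_a,E_{a+2})\bigr).$$

**2.1.2 Remark.**

1. If $b<a<b+d$, all the groups $\operatorname{Ext}^t(E_a,E_b)$ vanish. If $a\ge b+d$, they vanish for $t\neq n$, by Serre duality.
2. We have $0\ne R_a\ne U_a\otimes U_{a+1}$. Indeed, $R_a$ and $\operatorname{Hom}(E_a,E_{a+2})$ are spaces of maps between neighbours in the mutations at $a+1$ and at $a$, respectively. Such spaces are nonzero because evaluation is onto.
3. Left mutations and shifts suffice to produce all constructive helices. Mutations define an action of the braid group. Every braid is a positive braid times a power of the full twist, and the full twist only renumbers a helix.
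4. Duality exchanges left and right mutations. So the dual of a constructive bundle is constructive.

The goal of this part is the following theorem.

**2.1.3 Theorem.** *Let $(E_a)$ be a constructive helix and let $m\le0$. There is an exact monoidal functor $\Phi$ from the quiver Hecke modules with letters in $[m,n]$ to finite-dimensional vector spaces such that*
$$\Phi Z(a,b)=\operatorname{Hom}(E_a,E_b)\qquad(m\le a\le b\le n)$$
*and $\Phi(\nu)$ is composition.*

### 2.2 Duality Data.

Let $\mathcal C$ be the category of finite-dimensional integrable modules over $U'_q(\widehat{\mathfrak{sl}}_d)$. It is abelian, monoidal and rigid. The right dual $\mathcal DM$ comes with maps $M\otimes\mathcal DM\to\mathbf 1$ and $\mathbf 1\to\mathcal DM\otimes M$. The head of $M\otimes N$ is denoted by $M\nabla N$. A simple module $M$ is *real* if $M\otimes M$ is simple.

For simple $M$ and $N$, let $\mathfrak d(M,N)$ be the sum of the orders of the poles at $1$ of the two normalized $R$-matrices between them. This number is symmetric and invariant under $\mathcal D$.

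**2.2.1 Theorem.** ([KKKO], [KKOP1, §§3–4].) *Let $M$ and $N$ be real simple modules with $\mathfrak d(M,N)=1$. Then $M\otimes N\not\cong N\otimes M$. The module $M\otimes N$ has length two, with simple head $M\nabla N$ and simple socle $N\nabla M$. In particular, the socle is its only nonzero proper submodule.*

**Definition.** ([KKOP2].) A family of real simple modules $L_a$, indexed by a finite interval, is a *duality datum* of type $A$ if $\mathfrak d(L_a,L_b)$ equals $1$ for $|a-b|=1$ and $0$ for $|a-b|>1$. The datum is *strong* if, in addition, for every $l\ne0$,
$$\mathfrak d(L_a,\mathcal D^lL_b)=\begin{cases}1&\text{if }a=b\text{ and }l=\pm1,\\0&\text{otherwise.}\end{cases}$$

**2.2.2 Theorem.**

1. ([KKK], [KKOP2, §4].) *Every duality datum of type $A$, strong or not, defines an exact monoidal functor $F$ from the quiver Hecke modules with letters in its interval to $\mathcal C$. It satisfies $F\langle a\rangle=L_a$ and ignores shifts of the grading.*
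2. ([KKOP2, §5].) *If the datum is strong and $j$ is one of its indices, then the reflected family*
$$L'_j=\mathcal DL_j,\qquad L'_{j\pm1}=L_j\nabla L_{j\pm1},\qquad L'_a=L_a\quad(|a-j|>1)\tag{3}$$
*is again a strong duality datum of the same type.*

**Definition.** A *chain* is a sequence $(L_a)_{a\in\mathbb Z}$ in $\mathcal C$ such that any $n$ consecutive terms form a strong duality datum, and $L_{a+d}\cong\mathcal D^{\pm2}L_a$ with a sign independent of $a$.

**2.2.3 Lemma.** *Let $(L_a)$ be a chain.*

a) *Its restriction to any finite interval is a duality datum.*

b) *Applying (3) simultaneously at all indices congruent to $j$ modulo $d$ gives a chain.*

*Proof.* a) Write $b=b'+ld$ with $|a-b'|\le d/2\le n-1$. Then $a$ and $b'$ lie in an interval of $n$ integers, and $L_b\cong\mathcal D^{\pm2l}L_{b'}$. For $l=0$ there is nothing to prove. For $l\ne0$ we have $|a-b|\ge2$ and $\mathfrak d(L_a,L_b)=0$.

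b) Periodicity is preserved because $\mathcal D^2$ is a monoidal autoequivalence. On an interval of $n$ integers that contains an index congruent to $j$, the new family is a reflection of the old one. It is strong by 2.2.2(2).

Up to periodicity, the only remaining interval is $[j+1,j+n]$. Each condition to be checked involves at most two indices. Every pair except $\{j+1,j+n\}$ lies in $[j,j+n-1]$ or in $[j+2,j+n+1]$, and these intervals have been treated.

For the last pair, note that $L'_{j+n}\cong\mathcal D^{\pm2}L'_{j-1}$. Since $n\ge3$, the indices $j-1,j,j+1$ lie in an interval already treated. Hence $\mathfrak d(L'_{j+1},\mathcal D^lL'_{j-1})=0$ for all $l$, as required. $\square$

### 2.3 Existence of Lifts.

Let $V_z$ be the vector representation with spectral parameter $z$, and let $v_1,\dots,v_d$ be its standard basis. It is a real simple module. Its dual $\mathcal DV_z$ is the $n$-th fundamental module with parameter $(-q)^dz$, and $\mathcal D^2V_z=V_{q^{2d}z}$. The $R$-matrix between the first fundamental module and itself has denominator $z-q^2$. The one between the first and the $n$-th has denominator $z-(-q)^d$ [AK]. It follows that both sequences $(V_{q^{2a}})$ and $(V_{q^{-2a}})$ are chains.

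Over $U_q(\mathfrak{sl}_d)$, a product of two vector representations is the direct sum of the $q$-symmetric and the $q$-exterior square. So by 2.2.1, in one of these two chains the socle of the product of two consecutive terms is the $q$-exterior square. Denote this chain by $(L^0_a)$. The socle of $L^0_a\otimes L^0_{a+1}$ is spanned by the vectors
$$v_i\otimes v_j-\theta\,v_j\otimes v_i\qquad(i<j),\tag{4}$$
where $\theta$ is $q$ or $q^{-1}$, according to the convention for the coproduct.

We remove the factor $\theta$ by a twist of the kind introduced in [Re]. Choose $\zeta\in\Bbbk$ with $\zeta^{2d}=\theta$. Define an alternating form on $\mathbb Z^d$ by
$$B(\epsilon_i,\epsilon_j)=d\operatorname{sgn}(j-i)+2(i-j).$$
Since $\sum_jB(\epsilon_i,\epsilon_j)=0$, it descends to the weight lattice of $\mathfrak{sl}_d$. Let $\omega$ be the forgetful functor from $\mathcal C$ to vector spaces, with the tensor structure
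$$\omega(M\otimes N)\to\omega M\otimes\omega N,\qquad v\otimes v'\mapsto\zeta^{B(\operatorname{wt}v,\operatorname{wt}v')}\,v\otimes v'.$$
It is exact and faithful, and it is monoidal because $B$ is bilinear. In particular $\omega(\mathcal DM)=(\omega M)^*$, compatibly with evaluation and coevaluation.

**Definition.** A *lift* of a constructive helix is a chain $(L_a)$ together with identifications $\omega L_a=U_a$ under which $\omega\operatorname{soc}(L_a\otimes L_{a+1})=R_a$ for all $a$.

**2.3.1 Lemma.** *The helix $(\mathcal O(a))$ has a lift.*

*Proof.* The image of (4) in $\omega L^0_a\otimes\omega L^0_{a+1}$ is proportional to
$$v_i\otimes v_j-\zeta^{4(j-i)}v_j\otimes v_i .$$
Identify the vector $\zeta^{-4ia}v_i\in\omega L^0_a$ with the homogeneous coordinate $y_i\in U_a$. The displayed vector then becomes a multiple of $y_i\otimes y_j-y_j\otimes y_i$. These vectors span $R_a$. $\square$

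Given a lift, let $A_{a,b}$ be the quotient of $L_a\otimes\cdots\otimes L_{b-1}$ by the sum of the submodules
$$L_a\otimes\cdots\otimes\operatorname{soc}(L_c\otimes L_{c+1})\otimes\cdots\otimes L_{b-1}.$$
Since the algebra of the helix is quadratic,
$$\omega A_{a,b}=\operatorname{Hom}(E_a,E_b),\tag{5}$$
and composition comes from the natural morphisms $A_{a,b}\otimes A_{b,c}\to A_{a,c}$.

**2.3.2 Lemma.** *If a constructive helix has a lift, then so does its left mutation at $j$.*

*Proof.* Let $(L'_a)$ be the chain from 2.2.3 b), and put $K=E'_j$. From the sequence $0\to K\to E_j\otimes U_j\to E_{j+1}\to0$ we obtain, for $a\le j\le b$,
$$\operatorname{Hom}(E_a,K)=\ker\bigl(\operatorname{Hom}(E_a,E_j)\otimes U_j\to\operatorname{Hom}(E_a,E_{j+1})\bigr),$$
$$\operatorname{Hom}(K,E_b)=\operatorname{coker}\bigl(\operatorname{Hom}(E_{j+1},E_b)\to U_j^*\otimes\operatorname{Hom}(E_j,E_b)\bigr).$$
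In particular,
$$U'_{j-1}=\omega\operatorname{soc}(L_{j-1}\otimes L_j),\qquad U'_j=\omega(\mathcal DL_j),\qquad U'_{j+1}=\omega A_{j,j+2}.$$
By 2.2.1 these three modules are $L'_{j-1}$, $L'_j$ and $L'_{j+1}$. We make the same identifications at every index congruent to $j$.

Since $d\ge4$, the bundles $E_{j-2},E_{j-1},E_{j+2},E_{j+3}$ are unchanged. The formulas above show that the four new relation spaces are obtained by applying $\omega$ to the following submodules:
$$\begin{aligned}
R'_{j-2}:&\quad\ker\bigl(L_{j-2}\otimes L'_{j-1}\subset L_{j-2}\otimes L_{j-1}\otimes L_j\to A_{j-2,j}\otimes L_j\bigr),\\
R'_{j-1}:&\quad\ker\bigl(L'_{j-1}\otimes\mathcal DL_j\subset L_{j-1}\otimes L_j\otimes\mathcal DL_j\to L_{j-1}\bigr),\\
R'_{j}:&\quad\operatorname{im}\bigl(L_{j+1}\to\mathcal DL_j\otimes L_j\otimes L_{j+1}\to\mathcal DL_j\otimes A_{j,j+2}\bigr),\\
R'_{j+1}:&\quad\ker\bigl(A_{j,j+2}\otimes L_{j+2}\to A_{j,j+3}\bigr).
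\end{aligned}$$
Thus every $R'_a$ comes from a submodule of $L'_a\otimes L'_{a+1}$. This submodule is nonzero and proper by 2.1.2(2). By 2.2.1 it is the socle. $\square$

*Proof of Theorem 2.1.3.* By the two lemmas and 2.1.2(3), the helix has a lift $(L_a)$. Its restriction to $[m,n]$ is a duality datum by 2.2.3 a). Let $F$ be the functor given by 2.2.2(1), and put $\Phi=\omega F$.

Let $S_c$ be the kernel of $\langle c\rangle\circ\langle c+1\rangle\to Z(c,c+2)$. Both $\langle c\rangle\circ\langle c+1\rangle$ and $\langle c+1\rangle\circ\langle c\rangle$ have the two composition factors $S_c$ and $Z(c,c+2)$. If $F$ killed either factor, we would get $L_c\otimes L_{c+1}\cong L_{c+1}\otimes L_c$, contrary to 2.2.1. Therefore $FS_c=\operatorname{soc}(L_c\otimes L_{c+1})$.

The module $\langle a\rangle\circ\cdots\circ\langle b-1\rangle$ contains each ordering of its letters once. Its submodule $\cdots\circ S_c\circ\cdots$ is spanned by the words in which $c+1$ precedes $c$. The quotient by the sum of these submodules is thus $Z(a,b)$. By exactness $FZ(a,b)=A_{a,b}$, compatibly with products. Now apply (5). $\square$

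## 3. Stability of Restrictions.

### 3.1 Statement of the Results.

**3.1.1 Theorem.** (Main theorem.) *Let $E$ be a constructive bundle on $\mathbb P^n$, $n\ge3$.*

1. *The restriction of $E$ to every smooth hypersurface of degree $n+1$ is stable.*
2. *The restriction of $E$ to every smooth positive-dimensional complete intersection of hypersurfaces of degree $n+1$ is semistable.*
3. *For every $e>n+1$, the restriction of $E$ to a general hypersurface of degree $e$ is stable.*

*On the other hand, for each $1\le e\le n$ there is a constructive bundle which is not semistable on any smooth hypersurface of degree $e$.*

It will be deduced from the existence of supernatural bundles.

**3.1.2 Theorem.** *Let $(E_a)$ be a constructive helix and let $I$ be any set of $n$ integers. There is a vector bundle $N$ on $\mathbb P^n$ such that*
$$\operatorname{Ext}^t(E_a,N)\neq0\quad\Longleftrightarrow\quad a\notin I\ \text{ and }\ t=\#\{i\in I:i<a\}.$$

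### 3.2 Supernatural Bundles.

Fix $m\le0$ and a functor $\Phi$ as in 2.1.3. Put $X_k=[n-k,n]$ for $-1\le k\le n$, so that $X_{-1}$ is empty. If $|I|=k$, the complex $C(a,I)$ is formed with $X=X_k$.

**3.2.1 Lemma.** *Let $I\subset[m+d,0]$ have $k\le n$ elements, and suppose that $\Phi L(I,X_{k-1})\ne0$. Then there is a nonzero vector bundle $N_I$ with*
$$\operatorname{Ext}^t(E_a,N_I)=\Phi H^t(C(a,I))\qquad(m\le a\le n).$$
*Moreover, $\operatorname{Ext}^t(E_a,N_I)=0$ for $a<m$ and $t>0$.*

*Proof.* For $x\in X_k$ put $W_x=\Phi L(I,X_k\setminus x)$. The maps $\Phi(\eta):W_x\to U_x\otimes W_{x+1}$, followed by evaluation, give a sequence
$$\mathcal N:\qquad E_{n-k}\otimes W_{n-k}\to\cdots\to E_n\otimes W_n ,$$
which we place in degrees $0,\dots,k$.

For $m\le a\le n$ and $x\in X_k$ we have $\operatorname{Hom}(E_a,E_x)=\Phi Z(a,x)$, and the higher Ext groups vanish. Hence $\operatorname{Hom}(E_a,\mathcal N)=\Phi C(a,I)$. Taking $a=x$ shows that the square of the differential vanishes on $E_x\otimes W_x$. So $\mathcal N$ is a complex, and
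$$R\operatorname{Hom}(E_a,\mathcal N)=\Phi C(a,I)\qquad(m\le a\le n).$$

By hypothesis $W_{n-k}\neq0$. If $x$ is the largest index with $W_x\ne0$, then $R\operatorname{Hom}(E_x,\mathcal N)$ is a shift of $W_x$. Thus $\mathcal N$ is not exact.

The bundle $T=E_m\oplus\cdots\oplus E_{m+n}$ is tilting, and all its indices are smaller than the elements of $I$. By 1.3.1, $R\operatorname{Hom}(T,\mathcal N)$ is a module in degree $0$. A projective resolution of this module shows that, in the derived category, $\mathcal N$ is isomorphic to a bounded complex of sums of $E_m,\dots,E_{m+n}$ placed in degrees $\le0$.

It follows that $\mathcal N$ has cohomology only in degree $0$. Call this sheaf $N_I$. It is locally free, since $\mathcal N$ is a finite right resolution of it by bundles. The left resolution just obtained gives the last assertion of the lemma. $\square$

**3.2.2 Lemma.** *If $J\subset[m+d,0]$ has $k+1\le n+1$ elements, then $\Phi L(J,X_k)\ne0$.*

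*Proof.* We use induction on $k$. For $k=-1$ the module is the unit object. Otherwise write $J=\{a\}\cup I$ with $a=\min J$. By induction, 3.2.1 applies to $I$.

The bundles $E_{a-n},\dots,E_a$ generate the derived category. So $R\operatorname{Hom}(E_b,N_I)\ne0$ for some $b\in[a-n,a]$. By 1.3.1 this means that $\Phi L(\{b\}\cup I,X_k)\ne0$. If $b<a$, Lemma 1.2.1 c) gives an epimorphism
$$U_b\otimes\Phi L(\{b+1\}\cup I,X_k)\to\Phi L(\{b\}\cup I,X_k).$$
So we may replace $b$ with $b+1$, and continue until $b=a$. $\square$

*Proof of Theorem 3.1.2.* Any finite set of indices lies in $[m+d,0]$ after renumbering the helix and choosing $m$. Lemma 3.2.2 shows that the hypothesis of 3.2.1 then holds.

We first check that the classes of any $d$ members of the helix are linearly independent. Let $|I'|\le n$, and let $a$ be smaller than all the elements of $I'$. By 1.3.1 and the two lemmas, $\chi(E_i,N_{I'})=0$ for $i\in I'$, whereas $\chi(E_a,N_{I'})>0$. So $[E_a]$ is not in the span of the $[E_i]$ with $i\in I'$. Independence follows.

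Now put $N=N_I$. For $a\le n$ the required vanishing follows from 3.2.1 and 1.3.1. For $a>n$, the resolution $\mathcal N$ and 2.1.2(1) give $\operatorname{Ext}^t(E_a,N)=0$ for $t<n$.

Finally, let $a\notin I$. The class $[E_a]$ and the classes $[E_i]$, $i\in I$, form a basis of $K_0\otimes\mathbb Q$. The Euler form is nondegenerate and $[N]\ne0$, so $\chi(E_a,N)\ne0$. Hence the one remaining Ext group is nonzero. $\square$

**3.2.3 Corollary.** *For every constructive bundle $E$ there is a nonzero vector bundle $N$ such that*
$$H^\bullet(E\otimes N(-jd))=0\qquad(1\le j\le n).$$
*In other words, $E\otimes N$ is an Ulrich bundle for the anticanonical polarization.*

*Proof.* By 2.1.2(4), the bundles $E^*(d),\dots,E^*(nd)$ are $n$ members of a constructive helix. Apply 3.1.2 to them. $\square$

### 3.3 Quotients on Anticanonical Sections.

Fix a constructive bundle $E$ of rank $r$. Let $Z\subset\mathbb P^n$ be a complete intersection of codimension $c<n$, possibly singular or reducible. Let $Q$ be a quotient of $E|_Z$. We regard both as sheaves on $\mathbb P^n$, and put
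$$\lambda(Q)=\frac{\operatorname{ch}_c(Q)}{\operatorname{ch}_c(E|_Z)},\qquad\operatorname{ex}(Q)=\operatorname{ch}_{c+1}(Q)-\lambda(Q)\operatorname{ch}_{c+1}(E|_Z).$$
We call $\operatorname{ex}(Q)$ the *excess* of $Q$. It depends only on the Hilbert polynomials of the two sheaves. Dividing $Q$ by a subsheaf of dimension less than $\dim Z$ does not increase it. If $Z$ is smooth and $Q$ has rank $s>0$ on $Z$, the Riemann–Roch theorem gives
$$\lambda(Q)=s/r,\qquad\operatorname{ex}(Q)=s\bigl(\mu(Q)-\mu(E|_Z)\bigr).\tag{6}$$

The next lemma adapts the argument for Ulrich bundles in [CH, Theorem 2.9].

**3.3.1 Lemma.** *Suppose that $Z$ is cut out by $c$ forms of degree $d$. Then $\operatorname{ex}(Q)\ge0$. If $Q$ is pure of dimension $\dim Z$ and $\operatorname{ex}(Q)=0$, then $[Q]=\lambda(Q)[E|_Z]$ in $K_0\otimes\mathbb Q$.*

*Proof.* Take $N$ as in 3.2.3. Complete the equations of $Z$ to $n+1$ forms of degree $d$ without common zeros. They define a finite map $\pi:\mathbb P^n\to\mathbb P^n$ such that $Z=\pi^{-1}(\mathbb P^l)$, where $l=n-c$.

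The sheaves $\pi_*(E\otimes N)(-j)$ have no cohomology for $1\le j\le n$. By Beilinson's theorem, $\pi_*(E\otimes N)$ is a trivial bundle. Its restriction $\pi_*(E|_Z\otimes N)$ to $\mathbb P^l$ is then trivial too. So the quotient $G=\pi_*(Q\otimes N)$ is globally generated, and $\deg G\ge0$.

Put $\gamma=[Q]-\lambda(Q)[E|_Z]$. Its Chern character vanishes in degrees $\le c$ and equals $\operatorname{ex}(Q)$ in degree $c+1$. The projection formula gives
$$\chi\bigl(\gamma\cdot[N(td)]\bigr)=\chi(G(t))-\operatorname{rk}(G)\,\chi(\mathcal O_{\mathbb P^l}(t)).\tag{7}$$
Comparing the coefficients of $t^{l-1}$, we obtain
$$d^{\,l-1}\operatorname{rk}(N)\operatorname{ex}(Q)=\deg G\ge0 .$$

Suppose that $Q$ is pure and $\operatorname{ex}(Q)=0$. Then $G$ is torsion free, globally generated and of degree $0$. Choose $\operatorname{rk}G$ sections that are generically independent. They define a map $\mathcal O^{\operatorname{rk}G}\to G$ which is an isomorphism in codimension one. Its composition with the inclusion $G\subset G^{**}$ is therefore an isomorphism, so $G$ is trivial.

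Thus (7) vanishes for all $t$. The classes $[\mathcal O(td)]$ span $K_0\otimes\mathbb Q$, so $\gamma\cdot[N]=0$. Since $N$ has nonzero rank, $[N]$ is invertible in $K_0\otimes\mathbb Q$. Hence $\gamma=0$. $\square$

**3.3.2 Lemma.** *Let $Y$ be a hypersurface of degree $d$ and let $0<s<r$ be an integer. Then $\frac sr[E|_Y]\notin K_0$.*

*Proof.* Suppose the contrary, and let $p$ be a prime dividing the reduced denominator of $s/r$. Then $p$ divides $r$, and $[E|_Y]=[E]\bigl(1-(1-u)^d\bigr)$ is zero in
$$K_0/p=\mathbb F_p[u]/(u^d),\qquad u=1-[\mathcal O(-1)].$$

Let $\alpha$ be the order of $[E]$ in this local ring. Duality is an automorphism of the ring, so $[E^*]$ has order $\alpha$ as well. Since $\chi(E,E)=1$, the product $[E^*][E]$ is nonzero modulo $p$. Hence $2\alpha<d$.

The polynomial $1-(1-u)^d\in\mathbb F_p[u]$ has order $p^v$, the largest power of $p$ dividing $d$. Therefore $\alpha+p^v\ge d$. This gives $p^v>d/2$, and so $d=p^v$.

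Now $[\mathcal O(-d)]=1$ in $K_0/p$. By Serre duality, $\chi(F,G)\equiv(-1)^n\chi(G,F)\pmod p$ for all $F$ and $G$. In particular, $p$ divides $\dim U_a$ in every constructive helix. A left mutation thus replaces the rank of $E_{a+1}$ with
$$\dim U_a\cdot\operatorname{rk}E_a-\operatorname{rk}E_{a+1}\equiv-\operatorname{rk}E_{a+1}\pmod p .$$
By 2.1.2(3), all constructive bundles have rank congruent to $\pm1$ modulo $p$. This contradicts $p\mid r$. $\square$

**3.3.3 Corollary.** *Let $Y$ be a reduced hypersurface of degree $d$. Let $Q$ be a quotient of $E|_Y$ which has the same rank $s$ on every component of $Y$, with $0<s<r$. Then $\operatorname{ex}(Q)>0$.*

*Proof.* We may assume that $Q$ is pure. We have $\lambda(Q)=s/r$. By 3.3.1 the excess is nonnegative, and by 3.3.2 it is not zero. $\square$

### 3.4 Proof of the Main Theorem.

By (6), statement 1 follows from 3.3.3, and statement 2 follows from 3.3.1.

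For statement 3 we need one more lemma.

**3.4.1 Lemma.** *Let $Y_0=H_1\cup\dots\cup H_e$ be a union of $e\ge d$ general hyperplanes. Let $Q$ be a quotient of $E|_{Y_0}$ of rank $s$ on every $H_i$, with $0<s<r$. Then $\operatorname{ex}(Q)>0$.*

*Proof.* Let $Q_i$ be $Q|_{H_i}$ modulo torsion. For $S\subset[1,e]$, let $Q_S$ be the image of $Q$ in $\bigoplus_{i\in S}Q_i$. It is a quotient of the restriction of $E$ to $\bigcup_{i\in S}H_i$.

The cokernel of $Q_S\subset\bigoplus_{i\in S}Q_i$ is supported on the intersections $H_i\cap H_j$. At the generic point of $H_i\cap H_j$ it is a common quotient of $Q_i$ and $Q_j$, independent of $S\supset\{i,j\}$. There it is killed by the equations of both hyperplanes, and $Q_i$ is free of rank $s$ over $\mathcal O_{H_i}$. So its length $s_{ij}$ is at most $s$, and
$$\operatorname{ch}_2(Q_S)=\sum_{i\in S}\operatorname{ch}_2(Q_i)-\sum_{\{i,j\}\subset S}s_{ij}.$$
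The same formula holds for the restrictions of $E$, with $r$ in place of $s_{ij}$. Therefore
$$\operatorname{ex}(Q_S)=\sum_{i\in S}\operatorname{ex}(Q_i)+\sum_{\{i,j\}\subset S}(s-s_{ij}).$$

Put $P_1=\sum_{i=1}^e\operatorname{ex}(Q_i)$ and $P_2=\sum_{i<j}(s-s_{ij})\ge0$. By 3.3.3, $\operatorname{ex}(Q_S)>0$ whenever $|S|=d$. Averaging over these sets gives
$$\frac de\Bigl(P_1+\frac{d-1}{e-1}P_2\Bigr)>0 .$$
Hence $\operatorname{ex}(Q)\ge\operatorname{ex}(Q_{[1,e]})=P_1+P_2>0$. $\square$

Suppose that statement 3 fails. Geometric stability is an open condition, so $E$ is then not stable on the geometric generic member of a pencil joining $Y_0$ to a smooth hypersurface. After a finite base change we obtain a family $\mathcal Y$ over a discrete valuation ring, with closed fibre $Y_0$ and smooth generic fibre. On the generic fibre, $E$ has a quotient of rank $0<s<r$ and of nonpositive excess.

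Extend it to a quotient $\mathcal Q$ on $\mathcal Y$ that is flat over the base. Its closed fibre $Q$ has the same Hilbert polynomial, so $\operatorname{ex}(Q)\le0$. Since $Y_0$ is reduced, the local ring of $\mathcal Y$ at the generic point of $H_i$ is a discrete valuation ring with the same uniformizer as the base. By flatness $\mathcal Q$ is free of rank $s$ there. Thus $Q$ has rank $s$ on every $H_i$, which contradicts 3.4.1.

It remains to prove sharpness. For $1\le e\le n$ put
$$M_e=\ker\bigl(H^0(\mathcal O(e))\otimes\mathcal O\to\mathcal O(e)\bigr).$$
This bundle is constructive: move $\mathcal O(1),\dots,\mathcal O(e-1)$ past $\mathcal O(e)$ by right mutations, and then mutate the pair $(\mathcal O,\mathcal O(e))$. Its slope is negative. The equation of any hypersurface $Y$ of degree $e$ is a nonzero section of $M_e|_Y$. So $M_e|_Y$ is not semistable, and Theorem 3.1.1 is proved. $\square$

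## References.

[AK] T. Akasaka, M. Kashiwara, *Finite-dimensional representations of quantum affine algebras*, Publ. RIMS 33 (1997).

[B] A. Bondal, *Representations of associative algebras and coherent sheaves*, Math. USSR Izv. 34 (1990).

[BP] A. Bondal, A. Polishchuk, *Homological properties of associative algebras: the method of helices*, Russian Acad. Sci. Izv. Math. 42 (1994).

[Br1] M. C. Brambilla, *Cokernel bundles and Fibonacci bundles*, arXiv:math/0505290.

[Br2] M. C. Brambilla, *Semistability of certain bundles on a quintic Calabi–Yau threefold*, arXiv:math/0509599.

[CH] M. Casanellas, R. Hartshorne, *Stable Ulrich bundles*, Internat. J. Math. 23 (2012).

[CHS] I. Coskun, J. Huizenga, G. Smith, *Stability and cohomology of kernel bundles on projective space*, arXiv:2204.10247.

[DFR] M. Douglas, B. Fiol, C. Römelsberger, *The spectrum of BPS branes on a noncompact Calabi–Yau*, arXiv:hep-th/0003263.

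[EFW] D. Eisenbud, G. Fløystad, J. Weyman, *The existence of pure free resolutions*, arXiv:0709.1529.

[ES] D. Eisenbud, F.-O. Schreyer, *Betti numbers of graded modules and cohomology of vector bundles*, J. Amer. Math. Soc. 22 (2009).

[Fa] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[Fl] H. Flenner, *Restrictions of semistable bundles on projective varieties*, Comment. Math. Helv. 59 (1984).

[Fr] C. Fraser, *Braid group symmetries of Grassmannian cluster algebras*, Selecta Math. 26 (2020).

[GJ] S. Govindarajan, T. Jayaraman, *D-branes, exceptional sheaves and quivers on Calabi–Yau manifolds: from Mukai to McKay*, arXiv:hep-th/0010196.

[GR] A. Gorodentsev, A. Rudakov, *Exceptional vector bundles on projective spaces*, Duke Math. J. 54 (1987).

[KKK] S.-J. Kang, M. Kashiwara, M. Kim, *Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras*, Invent. Math. 211 (2018).

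[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compos. Math. 151 (2015).

[KKOP1] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Monoidal categorification and quantum affine algebras*, Compos. Math. 156 (2020).

[KKOP2] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *PBW theory for quantum affine algebras*, J. Eur. Math. Soc. 26 (2024); arXiv:2011.14253.

[KL] M. Khovanov, A. Lauda, *A diagrammatic approach to categorification of quantum groups I*, Represent. Theory 13 (2009).

[KO] S. Kuleshov, D. Orlov, *Exceptional sheaves on del Pezzo surfaces*, Russian Acad. Sci. Izv. Math. 44 (1995).

[KR] A. Kleshchev, A. Ram, *Homogeneous representations of Khovanov–Lauda algebras*, J. Eur. Math. Soc. 12 (2010).

[La] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

[LV] A. Lauda, M. Vazirani, *Crystals from categorified quantum groups*, Adv. Math. 228 (2011).

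[M] S. Mukai, *On the moduli space of bundles on K3 surfaces I*, in: Vector Bundles on Algebraic Varieties, Oxford Univ. Press, 1987.

[Re] N. Reshetikhin, *Multiparameter quantum groups and twisted quasitriangular Hopf algebras*, Lett. Math. Phys. 20 (1990).

[Ro] R. Rouquier, *2-Kac–Moody algebras*, arXiv:0812.5023.

[SV] S. Sam, K. VandeBogert, *From total positivity to pure free resolutions*, arXiv:2408.10408.

[T] A. Tomasiello, *D-branes on Calabi–Yau manifolds and helices*, arXiv:hep-th/0010217.

[Ze] A. Zelevinsky, *Resolvents, dual pairs, and character formulas*, Funct. Anal. Appl. 21 (1987).

[Zu] S. Zube, *The stability of exceptional bundles on three dimensional projective space*, in: Helices and Vector Bundles, London Math. Soc. Lecture Note Ser. 148, 1990.
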